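\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\Aut}{\mathrm{Aut}}

\title{Spread-out percolation on transitive graphs of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a vertex-transitive graph of superlinear growth, with balls of volume $\beta(r)$, and let $G_r$ be its $r$th power. Spanos and Tointon proved that $\beta(r)p_c(G_r)\to1$ if $G$ has polynomial growth. We remove that hypothesis and determine the error term. It has order $r^{-1}$ in growth degree $2$ and order $r^{-2}$ in growth degree $3$. In every other case we give an asymptotic formula for it in terms of return probabilities. We also prove an upper bound that is uniform in $G$.

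On $\Z^d$ the formula confirms conjectures of van der Hofstad and Sakai for $d=5,6$, and of Perkins and Zheng for $d=4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Comparison with a branching process shows that the critical probability $p_c$ for Bernoulli bond percolation on a graph of degree $\Delta$ is at least $1/(\Delta-1)$. One expects this bound to be nearly exact when the edges are allowed to be long. Penrose \cite{Pen} proved this for spread-out percolation on $\Z^d$, and Bollob\'as, Janson and Riordan \cite{BJR} gave another proof. Spanos and Tointon \cite{ST} extended it to transitive graphs of superlinear polynomial growth. In this paper we treat all transitive graphs of superlinear growth, and we find the next term in the expansion of $p_c$.

Our transitive graphs are infinite, connected and locally finite. Given such a graph $G$ and $r\in\mathbb N$, write $\beta(r)=\beta_G(r)$ for the number of vertices in a ball of radius $r$. Let $G_r$ be the graph obtained by joining all pairs of distinct vertices at distance at most $r$. By theorems of Gromov \cite{Gro} and Trofimov \cite{Tro}, either $\beta(r)\asymp r^d$ for an integer $d$, called the \emph{growth degree}, or $\beta$ has no polynomial upper bound, in which case we set $d=\infty$. \emph{Superlinear growth} means that $d\ge2$. When $d=1$ we have $p_c(G_r)=1$ for every $r$.

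Consider the random walk that jumps to a uniformly chosen vertex of the $r$-ball around its current position. Let $q_k$ be the probability that it is at its starting point after $k$ steps.

\begin{theorem}\label{thm:main}
Let $G$ be a transitive graph of growth degree $2\le d\le\infty$. Then $p_c(G_r)\sim1/\beta(r)$ as $r\to\infty$. More precisely:
\begin{enumerate}
\item[(i)] if $d\in\{2,3\}$, then $\beta(r)p_c(G_r)-1\asymp r^{1-d}$;
\item[(ii)] if $4\le d\le\infty$, then
\begin{equation}\label{eq:main}
\beta(r)p_c(G_r)-1\sim\frac2{\beta(r)}+\frac12\sum_{k=3}^{\beta(r)}(k+1)q_k.
\end{equation}
The right-hand side has order $r^{-4}\log r$ if $d=4$, and order $1/\beta(r)$ if $5\le d\le\infty$.
\end{enumerate}
\end{theorem}

The implied constants here depend on $G$. The same method gives a bound with no such dependence.

\begin{theorem}\label{thm:uniform}
There is an absolute constant $C$ such that, for every transitive graph $G$ of superlinear growth and every $r\ge4$,
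\[
\beta(r)p_c(G_r)\le1+\frac C{\sqrt{\beta(r-1)}}.
\]
\end{theorem}

The case $d=2$ of Theorem \ref{thm:main} shows that the exponent $1/2$ is optimal.

\medskip

Beyond polynomial growth, the closest earlier result is due to Hartarsky, Severo and Teixeira \cite{HST}. They prove that $p_c\le C/\Delta$ for every transitive graph of degree $\Delta$ and superlinear growth, with $C$ absolute. This had been conjectured by Easo and Hutchcroft \cite{EH}, who also showed that $p_c\Delta$ need not tend to $1$ as $\Delta\to\infty$. Theorem \ref{thm:uniform} says that it does tend to $1$, uniformly, among powers $G_r$ with $r\ge4$.

To our knowledge the error term has been studied only on $\Z^d$. For $d>6$, van der Hofstad and Sakai \cite{HS} obtained \eqref{eq:main} there by the lace expansion, and they conjectured it for $d=5,6$. For $d=2,3$ the lower bound in (i) is due to Frei and Perkins \cite{FP}, and the upper bound to Hong \cite{Ho1}. For $d=4,5,6$, Hong \cite{Ho2} proved lower bounds of the right order and recorded a conjecture of Perkins and Zheng for $d=4$.

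Both conjectures follow from Theorem \ref{thm:main}. Let $G$ be $\Z^d$ with the $\ell^\infty$ generators, and let $U_k$ be a sum of $k$ independent uniform points of $[-1,1]^d$. Then $r^dq_k\to2^{-d}\Prob(U_{k-1}\in[-1,1]^d)$ for fixed $k$, and the bounds of Lemma \ref{lem:fixed} allow us to sum these limits when $d\ge5$. When $d=4$, the local limit theorem gives $r^4k^2q_k\to9/(4\pi^2)$ as $k,r\to\infty$. Hence
\[
\deg(G_r)p_c(G_r)-1\sim
\begin{cases}
\dfrac9{2\pi^2}\dfrac{\log r}{r^4}&\text{if }d=4,\\[2ex]
(2r)^{-d}\Bigl(1+\frac12\sum_{k\ge2}(k+2)\Prob(U_k\in[-1,1]^d)\Bigr)&\text{if }d\ge5,
\end{cases}
\]
which are the conjectured formulas.

The proof in \cite{ST} renormalizes to $\Z^2$ inside a nilpotent Lie group, which is not possible without polynomial growth. We use a finite-size criterion instead. Its proof builds on the work of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST} on supercritical sharpness.

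\subsection{Organization of the paper}
Section \ref{s:setting} states the intermediate results and explains how they fit together. Section \ref{s:prelim} contains two preliminary lemmas, and Section \ref{s:compare} a comparison inequality. We prove the finite-size criterion in Section \ref{s:criterion} and verify its hypothesis in Section \ref{s:brw}. In Section \ref{s:trans} we establish the geometric estimates and deduce Theorems \ref{thm:main} and \ref{thm:uniform}.

\section{Main result and setting}\label{s:setting}

A \emph{kernel} on a countably infinite set $V$ is a symmetric stochastic matrix $J$ that has finitely supported rows and is invariant under a transitive group of permutations. Fix $o\in V$, and write $J(A,B)=\sum_{x\in A,y\in B}J(x,y)$. Under $\Prob_\lambda$, distinct vertices $x,y$ are joined by a Poisson number of edges with mean $\lambda J(x,y)$, independently for different pairs. Let $\cC(A)$ be the set of vertices connected to $A$, and let $\lambda_c$ be the threshold for the existence of an infinite cluster.

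The \emph{ball kernel} of $G$ is $J(x,y)=\mathbf 1(d_G(x,y)\le r)/\beta(r)$. For this kernel,
\begin{equation}\label{eq:pclambda}
p_c(G_r)=1-e^{-\lambda_c/\beta(r)}.
\end{equation}

For a general kernel put $q_k=J^k(o,o)$ and $q_k^*=\sup_{x,y}J^k(x,y)$, and define
\[
\Theta(T)=\frac12\sum_{k=1}^T(k+1)q_k,\qquad
b_\ell(T)=\sum_{k=1}^Tk\min\{1,k/\ell\}\,q_k^*,\qquad b=b_1.
\]
The sequence $q_k^*$ is non-increasing, so grouping terms in blocks of $j$ gives
\begin{equation}\label{eq:doubling}
b_\ell(jT)\le j^3b_\ell(T).
\end{equation}
The proof has three stages.

\subsection{A finite-size criterion}
Fix $T\in\mathbb N$. We shall work with $\lambda-1$ of order $1/T$. Let $(X_i)$ be the random walk with transition matrix $J$, and write $P_x$ for its law when started at $x$. A \emph{seed} at $z$ is the random set $\cS_z=\{X_1,\dots,X_T\}$ under $P_z$, sampled independently of everything else. Define
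\[
W=\frac1T\sum_{k=1}^TJ^k,\qquad
\kappa=\frac1{T^4}\sum_{k=1}^T\sum_{x\in V}P_x\bigl((X_0,\dots,X_{2T+k})\in\cdot\,\bigr).
\]
The \emph{size} $\|A\|$ of a set $A\subset V$ is the $\kappa$-mass of the walks that meet $A$. Thus $T^{-3}|A|\le\|A\|\le4T^{-2}|A|$. We call $(J,T)$ \emph{$\delta$-admissible} if
\begin{align}
Tb(T)&\le1/400,\label{eq:A}\\
W(B,V\setminus B)&\ge\delta\sqrt{T^3|B|}\qquad\text{whenever }T^3\le|B|<\infty.\label{eq:I}
\end{align}

\begin{theorem}\label{thm:criterion}
For all $\delta,\theta\in(0,1)$ there exists $n$ with the following property. If $(J,T)$ is $\delta$-admissible, $1+\delta/T\le\lambda\le1+1/T$ and $\Prob_\lambda(\|\cC(\cS_o)\|\ge n)\ge\theta$, then $\lambda_c\le\lambda+\delta/T$.
\end{theorem}

For transitive graphs of bounded degree, a criterion of this kind is equivalent to the locality theorem of Easo and Hutchcroft \cite{EH}. What we need is that $n$ depends on neither $J$ nor $T$.

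\subsection{Comparison with a branching random walk}
Consider the branching random walk in which a particle at $x$ has a Poisson$(\lambda)$ number of children, placed independently according to $J(x,\cdot)$. Order the particles breadth-first, starting from a single root. \emph{Retain} the root, and retain any other particle whose parent is retained and whose position is not that of an earlier retained particle. Let $\fm_\ell(\lambda)$ be the expected number of retained particles in generation $\ell$.

\begin{proposition}\label{prop:brw}
\begin{enumerate}
\item[(i)] If $\fm_\ell(\lambda)<1$, then $\lambda\le\lambda_c$.
\item[(ii)] For each $\delta\in(0,1)$ there exists $\theta>0$ such that, for each $n$, there exists $c>0$ with the following property. If $1\le\ell\le T$, $1\le\lambda\le1+1/T$, $\fm_\ell(\lambda)\ge1+\delta\ell/T$ and $Tb_\ell(T)\le c$, then $\Prob_\lambda(\|\cC(\cS_o)\|\ge n)\ge\theta$.
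\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:mean}
If $1\le\lambda\le1+1/\ell$, then
\[
\fm_\ell(\lambda)=\lambda^\ell\bigl(1-\xi+O(\ell^2b(\ell)^2)\bigr),\qquad\text{where}\quad
\sum_{n=1}^\ell\Theta(n)\le\xi\le\lambda^\ell\ell\,\Theta(2\ell),
\]
and the implied constant is absolute.
\end{proposition}

The idea of restarting a self-avoiding branching random walk every $\ell$ generations comes from \cite{FP,Ho2}, where it is used to bound $p_c$ from below. The case $\ell=1$ already gives the right order of magnitude for the upper bound.

\begin{corollary}\label{cor:crude}
For each $\delta\in(0,1/2]$ there exists $c(\delta)>0$ such that \eqref{eq:I} and $Tb(T)\le c(\delta)$ together imply $\lambda_c\le1+2/T$.
\end{corollary}

\begin{proof}
Take $\lambda=1+1/T$ and $c(\delta)\le1/400$. Then
\[
\fm_1(\lambda)=\sum_{y\ne o}(1-e^{-\lambda J(o,y)})\ge\lambda-4q_1^*\ge1+\frac1{2T}.
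\]
Now apply Proposition \ref{prop:brw}(ii) and Theorem \ref{thm:criterion}.
\end{proof}

\subsection{Return probabilities and isoperimetry}
The last stage converts volume growth into estimates on the ball kernel. Neither doubling nor unimodularity is assumed.

\begin{proposition}\label{prop:geom}
Let $J$ be the ball kernel of a transitive graph $G$. Let $1\le a\le r$, and put $\beta=\beta(r)$ and $\rho=\beta(r-a)/\beta$. Suppose that $d\ge2$ and $\alpha>0$ have the following property: every $\Aut(G)$-invariant graph $H$ with $G_a\subset H\subset G_r$ and $\beta_H(1)\ge\beta/2$ satisfies $\beta_H(n)\ge\alpha n^d\beta$ for all $n\ge1$. Then, for all $k,T\ge1$ and all finite $B$,
\begin{align}
q_k^*&\le C\beta^{-1}(\rho k)^{-d/2},\label{eq:heat}\\
W(B,V\setminus B)&\ge c\min\{1,\rho T\}\min\Bigl\{|B|,\sqrt{\beta\max\{1,\rho T\}^{d/2}|B|}\Bigr\},\label{eq:iso}
\end{align}
where $c,C>0$ depend only on $\alpha$ and $d$.
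\end{proposition}

\begin{remark}
We do not determine the constant in Theorem \ref{thm:main}(i), or show that one exists. In those dimensions the main contribution to $b(T)$ comes from loops of length comparable to $T$, so that $Tb_\ell(T)$ is not small at the critical scale. We also leave open the cases $r=2,3$ of Theorem \ref{thm:uniform}.
\end{remark}

\section{Preliminaries on Poisson percolation}\label{s:prelim}

Let $\nu$ be a measure on the finite subsets of $V$ that gives finite mass to the sets containing any one vertex. In \emph{$\nu$-percolation} we sample a Poisson process of intensity $\nu$ and connect the vertices of each sampled set to one another. We identify a walk with its vertex set. We identify $J$ with the measure giving mass $J(x,y)$ to each pair $\{x,y\}$, so that $\Prob_\lambda$ is $\lambda J$-percolation.

Write $\nu(A,B)$ for the mass of the sets that meet both $A$ and $B$. For $\nu=J$ and disjoint $A,B$ this agrees with our earlier notation. Write $\nu^K$ for the restriction of $\nu$ to the sets that avoid $K$. A \emph{ghost} of intensity $\nu$ is the union of the sets in an independent Poisson process of intensity $\nu$. We use the Harris inequality and the Mecke formula for Poisson processes, for which see \cite{LP}.

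\begin{lemma}\label{lem:onepoint}
There is an absolute constant $C_0\ge1$ with the following property. Assume \eqref{eq:A} and $1\le\lambda\le1+2/T$. Let $\mathcal U$ be either a seed $\cS_z$ or a ghost of intensity $h\kappa$ with $h\le1$. Then $\lambda\Prob_\lambda(x\lr\mathcal U)\le C_0/T$ for all $x$.
\end{lemma}

\begin{proof}
Let $u_k$ be the probability that a Poisson$(\lambda)$ Galton--Watson process survives for $k$ generations. Since $u_{k+1}=1-e^{-\lambda u_k}$, we have $1/u_{k+1}\ge1/(\lambda u_k)+1/2$, and so $u_T\le2e^2/T$. This bounds the probability that some vertex is at distance $T$ from $x$ in the open graph.

The expected number of open paths of length less than $T$ from $x$ to $\mathcal U$ is at most $e^2\sum_{k<T}\sum_yJ^k(x,y)\Prob(y\in\mathcal U)$. This is at most $4e^2/T$ for the ghost, and at most $e^2b(2T)$ for the seed. Now use \eqref{eq:doubling} and \eqref{eq:A}.
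\end{proof}

The next lemma is a version of the argument in \cite[\S2]{DERST}, which in turn builds on \cite{Hut}.

\begin{lemma}\label{lem:touch}
Let $\cC$ be the cluster of a finite set $A$ in $(\nu+\nu')$-percolation, and let $\cG$ be a ghost of intensity $\nu''$. For finite $K$, let $Q_K$ be the cluster of a ghost of intensity $(\nu'')^K$ in $\nu^K$-percolation. Then
\[
\sum_{K\text{ finite}}\Prob(\cC=K,\ K\cap\cG=\varnothing)\;\E\,e^{\nu'(K,Q_K)}\le1.
\]
\end{lemma}

\begin{proof}
Write the configuration as $\omega\cup\zeta$, where $\omega$ and $\zeta$ are independent with intensities $\nu$ and $\nu'$. Let $Q$ be the $\omega$-cluster of $\cG$. The event $\{\cC=K,\ K\cap\cG=\varnothing\}$ depends only on the sampled sets that meet $K$. Given this event, $Q$ has the law of $Q_K$. So the sum equals $\E[e^{\nu'(\cC,Q)};\ \cC\text{ finite},\ \cC\cap\cG=\varnothing]$.

Let $\cC'$ be the cluster of $A$ formed using only those sets of $\omega\cup\zeta$ that avoid $Q$. On the event above, $\cC'=\cC$ is finite and disjoint from $Q$, and no set of $\zeta$ meets both $\cC'$ and $Q$. Given $\omega$, $\cG$ and the sets of $\zeta$ that avoid $Q$, this last requirement has probability $e^{-\nu'(\cC',Q)}$.
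\end{proof}

\section{Replacing walks by edges}\label{s:compare}

In Section \ref{s:criterion} we shall add to the configuration a Poisson process of walks, that is, a finitary random interlacement in the sense of Bowen \cite{Bow}. Here we show that this helps no more than a small increase in $\lambda$ does. The proof is an interpolation in the style of Aizenman and Grimmett \cite{AG}.

\begin{proposition}\label{prop:compare}
Assume \eqref{eq:A}. Let $K$ be finite, and let $h>0$ and $\delta\in(0,1)$. Let $f(\lambda,s)$ be the probability that $K$ is not connected to a ghost of intensity $h\kappa^K$ in $\bigl(J^K+(\lambda-1)J+s\kappa\bigr)$-percolation. If $\lambda\ge1+\delta/T$, then
\[
f\Bigl(\lambda+\frac{18s}{\delta T},\,0\Bigr)\le f(\lambda,s).
\]
\end{proposition}

\begin{proof}
By monotone convergence we may restrict all intensities to subsets of a finite set $\Lambda\supset K$. Let $A$ be the cluster of $K$, let $B$ be the cluster of the ghost, and put $D=\Lambda\setminus(A\cup B)$. Write $\E'$ for expectation restricted to the event $A\cap B=\varnothing$. Then $-\partial_\lambda f=\E'J(A,B)$ and $-\partial_sf=\E'\kappa(A,B)$. It therefore suffices to prove that
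\begin{equation}\label{eq:piv}
\E'\kappa(A,B)\le\frac{18}{\delta T}\,\E'J(A,B).
\end{equation}

Give a walk $w=(w_0,\dots,w_k)$ the weight $J(w)=\prod_iJ(w_{i-1},w_i)$. Call $w$ a \emph{crossing} if $2\le k\le3T$, $w_0\in A$, $w_k\in B$, and all its other vertices lie in $D$. Let $\Sigma$ be the total weight of all crossings. A walk that meets both $A$ and $B$ contains, in one direction or the other, either a crossing or a single step from $A$ to $B$. There are at most $3T$ places where this can begin, so
\begin{equation}\label{eq:cross}
\kappa(A,B)\le6T^{-2}\bigl(J(A,B)+\Sigma\bigr).
\end{equation}

Call the edges of intensity $J^K$ \emph{blue}, and those of intensity $(\lambda-1)J$ \emph{red}. Given $A$ and $B$, the blue edges inside $D$ have their unconditioned law. Let $\tau(y,y')$ be the conditional probability that they connect $y$ to $y'$, and put
\[
\Sigma'=\sum_{y,y'\in D}J(A,y)\,\tau(y,y')\,J(y',B).
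\]

We first claim that $(\lambda-1)\E'\Sigma'\le\E'J(A,B)$. Adding a red edge from $A$ to $y$ leaves $B$ unchanged and puts $y'$ into the cluster of $K$. By the Mecke formula, it is enough to check that for given $y'\in A$ there is at most one red edge $e$ with the following two properties: deleting $e$ disconnects $y'$ from $K$, and the endpoint of $e$ that is then disconnected is joined to $y'$ by blue edges. Suppose $e'$ were a second such edge. Some connection from $K$ to $y'$ uses only blue edges after $e$, so it uses $e'$ before $e$. Both endpoints of $e'$, and hence $y'$, would then be connected to $K$ without using $e$. This contradiction proves the claim.

Next we claim that $\Sigma'\ge\Sigma/2$. Let $J_D$ be the restriction of $J$ to $D\times D$, and for a crossing $w$ of length $k$ put
\[
I(w)=\sum_{1\le i<j\le k-1}\ \sum_{l=0}^{3T}J_D^l(w_i,w_j).
\]
Bound $\tau(y,y')$ below by the probability that there is exactly one self-avoiding blue path of length at most $3T$ from $y$ to $y'$ in $D$. Given one such path, any other contains a run of different edges joining two distinct vertices of the first. The Mecke formula and a union bound therefore give $\Sigma'\ge\sum_wJ(w)(1-I(w))$. The sum may be taken over all crossings, since those that are not self-avoiding have $I(w)\ge1$.

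To bound $\sum_wJ(w)I(w)$, fix $i$, $l$ and $l'=j-i\ge1$, and use
\[
J_D^{l'}(u,v)\,J_D^l(u,v)\le q^*_{\max\{l,l'\}}\,J_D^{\min\{l,l'\}}(u,v).
\]
This replaces $w$ by a crossing that is no longer than $w$. Hence
\[
\sum_wJ(w)I(w)\le3T\sum_{l'=1}^{3T}\sum_{l=0}^{3T}q^*_{\max\{l,l'\}}\,\Sigma=6Tb(3T)\,\Sigma\le\Sigma/2,
\]
by \eqref{eq:doubling} and \eqref{eq:A}.

The two claims give $\E'\Sigma\le(2T/\delta)\E'J(A,B)$. Together with \eqref{eq:cross}, this proves \eqref{eq:piv}.
\end{proof}

\section{The finite-size criterion}\label{s:criterion}

Throughout this section $(J,T)$ is $\delta$-admissible and $Y=\|\cC(\cS_o)\|$. Constants depend only on $\delta$ and $\theta$. We shall show that if clusters of intermediate size are unlikely, then after a small increase in $\lambda$ they are much less likely, over a range of sizes that extends further.

\begin{proposition}\label{prop:step}
For all $\delta,\theta\in(0,1)$ the following holds for every sufficiently large integer $L$. Let $m\ge1$ and $n\ge m':=m^2L^{40}$. Suppose that $\lambda\ge1+\delta/T$ and that $\lambda^+:=\lambda+40/(\delta\sqrt L\,T)\le1+2/T$. If
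\begin{equation}\label{eq:hyp}
\Prob_\lambda(Y\ge n)\ge\theta\qquad\text{and}\qquad\Prob_\lambda(m\le Y<n)\le e^{-L},
\end{equation}
then $\Prob_{\lambda'}(m'\le Y<Ln)\le e^{-2L^4}$ for all $\lambda'\ge\lambda^+$.
\end{proposition}

We first deduce the criterion from this.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
We apply Proposition \ref{prop:step} with $\theta/2$ in place of $\theta$. Let $L_0$ be a large integer and put $L_j=L_0^{4^j}$. Given $m_0\ge1$, define $m_{j+1}=m_j^2L_j^{40}$. By induction $m_j\le m_0^{2^j}L_j^{20}$, so there is a least $j_0\ge2$ such that $m_j\le L_j^{21}$ for all $j\ge j_0$. Put $\Phi(m_0)=m_{j_0}$.

Let $n$ be the result of applying $\Phi$ to $1$ a total of $\lceil e^{L_0}\rceil$ times. By the pigeonhole principle, some $m_0$ among these iterates satisfies $n_1:=\Phi(m_0)\le n$ and $\Prob_\lambda(m_0\le Y<n_1)\le e^{-L_0}$.

We construct increasing sequences $\lambda_j$ and $n_j$, with $n_j\ge m_{j+1}$, such that
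\begin{equation}\label{eq:ind}
\Prob_{\lambda'}(m_j\le Y<n_j)\le e^{-2L_j}\qquad\text{for all }\lambda'\ge\lambda_j.
\end{equation}
One application of the proposition gives the case $j=1$. Given \eqref{eq:ind}, apply the proposition with $(m,n,L)=(m_j,n_j,L_j)$. Since $m_{j+1}\le n_j$, its conclusion and \eqref{eq:ind} give
\[
\Prob_{\lambda'}(m_j\le Y<L_jn_j)\le e^{-2L_j}+e^{-2L_{j+1}}\le e^{-L_j}
\]
at all sufficiently increased parameters $\lambda'$. So we may apply it again with $L_jn_j$ in place of $n_j$, and so on. After $336$ applications we obtain \eqref{eq:ind} for $j+1$, with $n_{j+1}=L_j^{336}n_j$. If $j+2\le j_0$, then $n_{j+1}\ge n_1\ge m_{j+2}$. Otherwise $n_{j+1}\ge L_j^{336}=L_{j+2}^{21}\ge m_{j+2}$.

Each application raises the parameter by $40/(\delta\sqrt{L_j}\,T)$. It lowers the probability that $Y$ reaches the current upper threshold by at most $e^{-2L_{j+1}}$. For large $L_0$ these changes sum to at most $\delta/T$ and $\theta/2$ respectively, so the hypotheses of the proposition hold throughout. We conclude that $\Prob_{\lambda+\delta/T}(Y=\infty)\ge\theta/2$.
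\end{proof}

\subsection{Collecting contacts}
Assume the hypotheses of Proposition \ref{prop:step}, and put
\[
\mu=T^{-1}J+\kappa,\qquad h=L/n,\qquad\sigma=L^{-7},\qquad N=L^5,\qquad\eta=L^{-1/2}.
\]
Fix a finite set $K$ with $\|K\|\ge m'$. For $R\subset V\setminus K$, we measure the contact between $K$ and $R$ by $\Psi(R)=\mu(K,R)$. As in \cite{DERST}, we grow a set outside $K$ in stages, using seeds placed midway between it and $K$ to create new contacts. Here the seeds are the two ends of a random walk, and a successful stage gains contact of order $L$.

Let $\omega$ be $\lambda J^K$-percolation. For $A\subset V\setminus K$, write $\overline A$ for the union of the $\omega$-clusters that meet $A$. A \emph{round} turns a set $R$ into a larger set $R^+$, as follows. Sample a new Poisson process of intensity $\sigma\mu^K$ and a new ghost of intensity $\sigma h\kappa^K$. Let $B$ be the union of $R$, the sampled sets that meet $R$, and the ghost. Then put $R^+=\overline B$.

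We perform successive rounds starting from $\varnothing$. Given the history up to the current set $R$, the configuration $\omega$ has no edge between $R$ and $D:=V\setminus(K\cup R)$, and its restriction to $D$ has its unconditioned law. Probabilities in the following lemma are conditional on this history.

\begin{lemma}\label{lem:dichotomy}
There exists $c>0$ such that, for large $L$ and every $R$, at least one of the following holds:
\[
\textup{(a)}\ \ \E\Psi(R^{++})\ge cL^6;\qquad
\textup{(b)}\ \ \Prob\bigl(\Psi(R^{++})\ge\Psi(R)+cL\bigr)\ge c\sigma^2.
\]
\end{lemma}

We prove the lemma at the end of the section.

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $g_j(R)$ be the expectation of $e^{\eta\Psi}$ after $2j$ rounds started from $R$. By induction on $j$,
\[
g_j(R)\ge(c\sigma^2)^j\exp\bigl(\eta\min\{\Psi(R)+cjL,\ cNL\}\bigr).
\]
Indeed, case (a) gives this at once by Jensen's inequality, and in case (b) we apply the inductive hypothesis to $R^{++}$. Since $\eta L=\sqrt L$ is much larger than $\log(1/c\sigma^2)$, we obtain $g_N(\varnothing)\ge e^N$.

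The $2N$ rounds use total intensity $2N\sigma\mu^K\le\eta\mu^K$, and their ghosts have total intensity $h'\kappa^K$, where $h'=2/(Ln)$. Let $Q_K$ be the cluster of a ghost of intensity $h'\kappa^K$ in $(\lambda J+\eta\mu)^K$-percolation. We have shown that
\begin{equation}\label{eq:expmoment}
\E\,e^{\eta\mu(K,Q_K)}\ge e^N\qquad\text{for every finite }K\text{ with }\|K\|\ge m'.
\end{equation}

We now remove the walks. Fix such a $K$, and apply Lemma \ref{lem:touch} with
\[
A=K,\qquad\nu=(\lambda J+\eta\mu)^K,\qquad\nu'=\eta\mu,\qquad\nu''=h'\kappa^K.
\]
An infinite cluster meets the ghost almost surely, and \eqref{eq:expmoment} applies to every finite set containing $K$. So $K$ fails to connect to the ghost with probability at most $e^{-N}$. In the notation of Proposition \ref{prop:compare}, monotonicity gives $f(\lambda+2\eta/T,2\eta)\le e^{-N}$. Hence $f(\lambda_1,0)\le e^{-N}$, where
\[
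\lambda_1=\lambda+\frac{2\eta}T+\frac{36\eta}{\delta T}\le\lambda^+-\frac\eta T.
\]

Let $Q'_K$ be the cluster of the ghost in $\lambda_1J^K$-percolation, so that $f(\lambda_1,0)=\E\,e^{-(\lambda_1-1)J(K,Q'_K)}$. Jensen's inequality gives $\E J(K,Q'_K)\ge NT/2$. A second use of it gives
\[
\E\,e^{(\lambda'-\lambda_1)J(K,Q'_K)}\ge e^{\eta N/2}\qquad\text{for all }\lambda'\ge\lambda^+.
\]

Finally, apply Lemma \ref{lem:touch} with $A=\cS_o$, $\nu=\lambda_1J$, $\nu'=(\lambda'-\lambda_1)J$ and $\nu''=h'\kappa$. A set of size less than $Ln$ avoids this ghost with probability at least $e^{-2}$. Therefore
\[
\Prob_{\lambda'}(m'\le Y<Ln)\le e^{2-\eta N/2}\le e^{-2L^4}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:dichotomy}}
We may assume that $\Psi(R)\le L^6$, as otherwise (a) holds. In particular $h\Psi(R)\le1$. For $A\subset D$ put
\[
t(A)=\mu^K(A,R)+h\kappa^K(A,A),
\]
and put $t(A)=\infty$ if $A$ meets $R$. Then $A$ avoids $B$ with probability $e^{-\sigma t(A)}$. Let $c_1=\theta/(12C_0)$, with $C_0$ as in Lemma \ref{lem:onepoint}.

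\medskip\noindent\emph{Step 1: the types of a seed.}
We claim that, for every $z$, the seed $\cS=\cS_z$ satisfies one of the following with probability at least $\theta/8$:
\begin{enumerate}
\item[(T0)] $\cS$ avoids $K$ and $t(\overline\cS)\ge c_1$;
\item[(T1)] $\cS$ meets $K$;
\item[(T2)] $\cS\subset D$, $\|\overline\cS\|<m$ and $J(K,\overline\cS)\ge c_1T$;
\item[(T3)] $\cS\subset D$ and $\Psi(R\cup\overline\cS)\ge\Psi(R)+c_1L$.
\end{enumerate}

Extend $\omega|_D$ to an auxiliary configuration on $V$ with law $\Prob_\lambda$, and let $\cG$ be a ghost of intensity $h\kappa$. By \eqref{eq:hyp} and transitivity,
\[
\Prob(\cS\lr\cG)\ge\theta/2,\qquad\Prob\bigl(\|\cC(\cS)\|\ge m,\ \cS\not\lr\cG\bigr)\le2e^{-L}.
\]
Put $\Xi=h\|\overline\cS\|+C_0T^{-1}J(\overline\cS,K\cup R)$ if $\cS\subset D$, and $\Xi=\infty$ otherwise.

Condition on $\overline\cS$, and suppose that $\Xi<\infty$. The ghost avoids $\overline\cS$ with probability $e^{-h\|\overline\cS\|}$. If it does, then $\cS\lr\cG$ requires some $x\in K\cup R$ that has an open edge to $\overline\cS$ and is connected to $\cG$ off $\overline\cS$. By Lemma \ref{lem:onepoint} and convexity, a given $x$ fails to do this with probability at least $\exp(-C_0T^{-1}J(\overline\cS,x))$. The Harris inequality then shows that $\cS\not\lr\cG$ has conditional probability at least $e^{-\Xi}$.

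It follows that $\Prob(\Xi\ge\theta/4)\ge\theta/4$, and that $\Prob(\|\overline\cS\|\ge m,\ \Xi\le L/2)\le2e^{-L/2}\le\theta/8$. So with probability at least $\theta/8$ we have $\Xi\ge\theta/4$ and, in addition, either $\Xi>L/2$ or $\|\overline\cS\|<m$.

Suppose that this happens and that (T0) and (T1) fail. Then $\cS\subset D$ and $T^{-1}J(\overline\cS,R)\le t(\overline\cS)<c_1$. If $\|\overline\cS\|<m$, then $h\|\overline\cS\|\le\theta/12$, and $\Xi\ge\theta/4$ gives (T2). If $\Xi>L/2$, put $\psi=\Psi(R\cup\overline\cS)-\Psi(R)$. Then $T^{-1}J(\overline\cS,K)\le\psi$, and
\[
h\|\overline\cS\|\le t(\overline\cS)+h\Psi(R\cup\overline\cS)\le c_1+1+\psi.
\]
Thus $L/2<3+2C_0\psi$, which gives (T3). This proves the claim.

\medskip\noindent\emph{Step 2: finding many walks that run midway.}
Let $Z$ be the set of $z$ for which (T0) has probability at least $\theta/16$. For some constant $c_2>0$,
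\begin{equation}\label{eq:Z}
\Prob(\cS_z\text{ avoids }K\text{ and meets }R^+)\ge c_2\sigma\qquad(z\in Z).
\end{equation}
For $z\notin Z$, one of (T1)--(T3) holds with probability at least $\theta/16$.

The set $V\setminus Z$ is finite. To see this, measure distance in steps of $J$, and take $z$ far from $K$. Then (T1) is impossible. Each of (T2) and (T3) forces $\overline\cS$ to come within distance $3T$ of $K$, and hence to contain more than $c_1T^3/h$ vertices at distance greater than $3T$ from $K$. This implies (T0), so $z\in Z$ by Step 1.

For a walk $(X_0,\dots,X_{2T+k})$ write $z=X_T$ and $z'=X_{T+k}$. Call $\{X_0,\dots,X_{T-1}\}$ its \emph{first seed}, $(X_0,\dots,X_{T+k})$ its \emph{head}, and the remainder its \emph{tail}. Under $\kappa$ the pair $(z,z')$ has mass $T^{-3}W(z,z')$. Given the middle segment, the first seed and the tail are independent copies of $\cS_z$ and $\cS_{z'}$.

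Let $a_1$ be the mass of the walks with $z'\in Z$ whose head meets $K$. Applying \eqref{eq:Z} to their tails gives $\E\Psi(R^+)\ge c_2\sigma a_1$. So (a) holds if $a_1\ge\|K\|/4$, and we may assume otherwise. By reversibility, the walks whose head meets $K$ have mass at least $\|K\|/2$. Hence $T^{-3}|V\setminus Z|\ge\|K\|/4\ge m'/4$, and \eqref{eq:I} gives
\[
M:=\kappa(z\notin Z,\ z'\in Z)\ge\delta\sqrt{m'}/2=\delta mL^{20}/2\ge1.
\]
Note that $M<\infty$.

Let $\mathcal M$ be the set of walks with $z\notin Z$ and $z'\in Z$ whose head avoids $K$. For $i=2,3$, let $a_i$ be the expected mass of the walks in $\mathcal M$ whose first seed satisfies (T$i$). Then $a_1+a_2+a_3\ge\theta M/16$, so one of the three terms is at least $\theta M/48$. If it is $a_1$, then (a) holds.

\medskip\noindent\emph{Step 3: the case $a_3\ge\theta M/48$.}
Let $M'\le M$ be the mass of the walks in $\mathcal M$ that avoid $K$, meet $R^+$, and have a first seed satisfying (T3). For a fixed walk, the last two events are increasing. The Harris inequality and \eqref{eq:Z} therefore give $\E M'\ge c_2\sigma a_3$.

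The second round samples one of these walks with conditional probability $1-e^{-\sigma M'}$, which by concavity is at least $\sigma M'/(2M)$. If it does, then $R^{++}$ contains the $\omega$-clusters of that walk's first seed. This gives (b).

\medskip\noindent\emph{Step 4: the case $a_2\ge\theta M/48$.}
For $F\subset D$, let $w(F)\le\|F\|$ be the mass of the walks in $\mathcal M$ whose first seed meets $F$. Write $F_y=\overline{\{y\}}$. By the definition of (T2),
\begin{equation}\label{eq:small}
\sum_{y\in D}T^{-1}J(K,y)\,\E\bigl[w(F_y);\ \|F_y\|<m\bigr]\ge c_1a_2.
\end{equation}
We shall show that, for some constant $c_3>0$ and every possible value $F$ of $F_y$ with $\|F\|<m$,
\begin{equation}\label{eq:glue}
\Prob(y\in R^{++}\mid F_y=F)\ge c_3\sigma^2w(F)/m.
\end{equation}
Since $\Psi(R^{++})\ge T^{-1}J(K,R^{++})$, these two bounds give $\E\Psi(R^{++})\ge c_1c_3\sigma^2a_2/m$, and (a) follows.

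Let $Q$ be the union of $B$ with those clusters of $\omega|_{D\setminus F}$ that meet $B$. The pair $(B,Q)$ is independent of the event $F_y=F$. Put $\chi=1$ if $B$ meets $F$, and $\chi=\min\{1,\mu^K(F,Q)\}$ otherwise. We have $Q\subset R^+$. Given $F_y=F$, the vertex $y$ belongs to $R^{++}$ if $B$ meets $F$, or if the second round samples a set meeting both $F$ and $Q$. So the left-hand side of \eqref{eq:glue} is at least $\sigma\E\chi/2$.

To bound $\E\chi$, we work without conditioning on $F_y$. Suppose that $B$ avoids $F$, and that a seed $\cS_{z'}$ avoids $K$ and $Q$ but meets $R^+$. Then there is an open edge from $Q$ to some $x\in F$, and an open path outside $Q$ from $x$ to the seed. Given $(B,Q)$, Lemma \ref{lem:onepoint} bounds the probability of this by $\min\{1,C_0T^{-1}J(F,Q)\}\le C_0\chi$. Hence, for $z'\in Z$, \eqref{eq:Z} gives
\[
c_2\sigma\le\Prob\bigl(B\cap F=\varnothing,\ \cS_{z'}\text{ avoids }K\text{ and meets }Q\bigr)+C_0\E\chi.
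\]
Integrate this over the heads of the walks counted by $w(F)$, taking $\cS_{z'}$ to be the tail. When $B$ avoids $F$ we have $\kappa^K(F,Q)\le m\chi$, because $\|F\|<m$. We obtain $c_2\sigma w(F)\le(1+C_0)m\,\E\chi$, which proves \eqref{eq:glue}. \qed

\section{Branching random walks}\label{s:brw}

Run the branching random walk from one or more roots in generation $0$. Write $\phi(u)$ for the position of a particle $u$, and $u'\preceq u$ if $u'$ is $u$ or an ancestor of $u$. The \emph{family} of a particle whose generation is divisible by $\ell$ consists of that particle and its descendants in the next $\ell$ generations. Retain all the roots. Within the family of each retained particle, apply the retention rule of Section \ref{s:setting}, ignoring all other families. The retained particles in generations $0,\ell,2\ell,\dots$ then form a Galton--Watson process with mean $\fm=\fm_\ell(\lambda)$.

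Give each $x\in V$ a list of out-neighbours, namely the positions of the children of the first retained particle at $x$. If there is no such particle, sample the list independently. Revealing offspring in breadth-first order shows that the lists are independent Poisson processes with intensities $\lambda J(x,\cdot)$. An exploration of a percolation cluster examines each edge from one end only. So the set of vertices reachable from the roots through these lists has the law of the cluster of the roots under $\Prob_\lambda$, and we identify the two.

\begin{proof}[Proof of Proposition \ref{prop:brw}]
Every child of a retained particle is at the position of some retained particle. The cluster is therefore contained in the set of such positions, and this set is almost surely finite if $\fm<1$. This proves (i).

For (ii), place $T$ roots at the points $X_1,\dots,X_T$ of the seed. Join consecutive roots by edges, so that all the particles form a single tree indexing a random walk. Fix $M\in\mathbb N$, and consider only generations up to $MT$.

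Let $N_i$ be the number of retained particles in generation $i$. Each generation of a family has mean at least $\fm\lambda^{-\ell}\ge1/e$. By comparison with the unpruned process, it has second moment $O(\ell)$. The variance formula for Galton--Watson processes gives
\[
\mathrm{Var}(N_{j\ell})=O\bigl(T\ell\,\fm^{2j}/(\fm-1)\bigr)=O\bigl(T^2\fm^{2j}/\delta\bigr).
\]
It follows that $\E N_i\ge T/e$ and $\E N_i^2=O((\E N_i)^2/\delta)$ for every $i$. By the Minkowski and Paley--Zygmund inequalities, there is a constant $\theta=\theta(\delta)>0$ such that at least $MT^2/6$ particles are retained with probability at least $2\theta$.

Call a retained particle $u$ \emph{spoilt} if some $u'\preceq u$ shares its position with another retained particle $w$. The retained particles that are not spoilt occupy distinct vertices of $\cC(\cS_o)$. Let $A$ be the set of these vertices.

We bound the number of spoilt particles by counting triples $(u,u',w)$ in the unpruned tree, with $u'$ and $w$ at tree distance $k$. There are $T$ choices for the root of $u$, and at most $MT+1$ choices for each of the generations of $u$ and $u'$. The path from $u'$ to $w$ follows the line of descent of $u$ and the edges between roots for some number of steps, and then branches off, which gives $O(k)$ further choices. Each resulting shape occurs at most $e^{2M}$ times in expectation, and has $\phi(u')=\phi(w)$ with probability $q_k$. Moreover $u'$ and $w$ share no family, so the generation of $u'$ is within $k$ of a multiple of $\ell$. Hence, by \eqref{eq:doubling}, the expected number of spoilt particles is at most
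\[
C_MT^3\sum_{k\le(2M+1)T}k\min\{1,k/\ell\}\,q_k^*\le C'_MT^3b_\ell(T).
\]

Decomposing a walk at its last visit to $A$ gives
\[
\|A\|\ge2T^{-2}\sum_{x\in A}P_x(X_1,\dots,X_{3T}\notin A)\ge2T^{-2}\Bigl(|A|-\sum_{u,w}\sum_{l=1}^{3T}J^l(\phi(u),\phi(w))\Bigr).
\]
The expected number of pairs $(u,w)$ at tree distance $k\ge0$ is at most $C_MT^2(k+1)$. Since $\ell\le T$, the expectation of the double sum is at most
\[
C_MT^2\sum_{k\le(2M+1)T}\ \sum_{l=1}^{3T}(k+1)q^*_{k+l}\le C'_MT^3b_\ell(T).
\]
Choose $M$ with $2(M/6-1)\ge n$. If $Tb_\ell(T)$ is small enough, then by Markov's inequality the number of spoilt particles and the double sum total at most $T^2$ with probability at least $1-\theta$. Thus $\|A\|\ge n$ with probability at least $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}]
Add to the tree a distinguished line of descent $u_0,\dots,u_\ell$ from the root, inserting each $u_n$ at a uniformly random place among its siblings. By the Mecke formula, $\fm_\ell(\lambda)=\lambda^\ell\,\Prob(u_\ell\text{ is retained})$.

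Let $X$ be the number of pairs $(u_n,w)$ in which $w$ is earlier than $u_n$ and $\phi(w)=\phi(u_n)$. Classify $w$ by the numbers $i$ and $j$ of generations from the last common ancestor to $u_n$ and to $w$. When $j=i$, the particle $w$ is the earlier one with probability $1/2$. Hence
\[
\xi:=\E X=\sum_{n=1}^\ell\sum_{i=1}^n\Bigl(\sum_{j=0}^{i-1}\lambda^jq_{i+j}+\frac12\lambda^iq_{2i}\Bigr).
\]
The pairs $(i,j)$ with $i+j=k$ have total weight $(k+1)/2$, which gives the stated bounds on $\xi$.

If $X=0$, then $u_\ell$ is retained. If $u_\ell$ is retained and $(u_n,w)$ is counted by $X$, then $w$ is not retained, so some $w'\preceq w$ shares its position with an earlier particle $w''$. Let $X'$ be the number of quadruples $(u_n,w,w',w'')$ with these two coincidences. Then
\[
1-X\le\mathbf 1(u_\ell\text{ is retained})\le1-X+X(X-1)+X'.
\]

It remains to show that $X(X-1)$ and $X'$ have expectation $O(\ell^2b(\ell)^2)$. Each counts configurations with two distinct coincident pairs of particles. Such a configuration is described by a graph obtained from the path $u_0\cdots u_\ell$ by twice performing the following operation: subdivide at two points, and join them by a new edge. The new edge represents a side branch closed up by a coincidence. The resulting graph is connected and loopless. It has four vertices of degree $3$ and seven edges, two of which are pendant.

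There are boundedly many such graphs. Each edge $e$ has a length $k_e\in[0,\ell]$, and the length of the last pendant edge is determined by the others. Every cycle has positive length, since the two pairs are distinct. Each choice of graph and lengths occurs at most $\lambda^{2\ell}\le e^2$ times in expectation.

Take a spanning tree of minimal total length, and let $e_1,e_2$ be the two edges outside it. Bound their transition probabilities by $q^*$ and sum over the positions of the vertices of the tree. This shows that both coincidences occur with probability at most $q^*_{k_{e_1}}q^*_{k_{e_2}}$.

By minimality, $e_i$ is a longest edge of its fundamental cycle, and in particular $k_{e_i}\ge1$. We can choose distinct tree edges $f_1,f_2$ on the two fundamental cycles. Otherwise three edges would be parallel, and their endpoints would form a component. Summing over $k_{f_i}\le k_{e_i}$, over $k_{e_1}$ and $k_{e_2}$, and over the two remaining free lengths gives $O(\ell^2b(\ell)^2)$.
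\end{proof}

\section{Transitive graphs}\label{s:trans}

From now on $J$ is the ball kernel of $G$, and $\beta=\beta(r)$. Write $\cE(f)=\langle f,(1-J)f\rangle$. Note that $q_1=q_2=q_1^*=1/\beta$, and that $q_{2k}^*=q_{2k}$ by the Cauchy--Schwarz inequality.

The following proof adapts the averaging argument of Coulhon and Saloff-Coste \cite{CSC}, with a generating set that depends on the function being tested.

\begin{proof}[Proof of Proposition \ref{prop:geom}]
Give $\Gamma=\Aut(G)$ the left Haar measure in which the stabilizer $\Gamma_o$ has measure $1$. Then $S^j=\{s\in\Gamma:d_G(o,so)\le j\}$ has measure $\beta(j)$.

For a non-zero summable $f\ge0$ on $V$, put $F_s(g)=f(gso)$ and $F=F_{\mathrm{id}}$. For $p\in\{1,2\}$ put $\gamma_p(s)=\|F-F_s\|_p/\|F\|_p$. This function is bi-invariant under $\Gamma_o$. Right translation by $s$ multiplies all $L^p$ norms by a common factor, which differs from $1$ by at most $\gamma_p(s)$. Consequently
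\begin{equation}\label{eq:subadd}
1+\gamma_p(st)\le(1+\gamma_p(s))(1+\gamma_p(t)),
\end{equation}
and $\gamma_p(s^{-1})\le2\gamma_p(s)$ whenever $\gamma_p(s)\le1/2$. We also have
\begin{equation}\label{eq:average}
\int_\Gamma\langle F,F_s\rangle\,ds=\|f\|_1^2.
\end{equation}

Define $\tau$ by $\cE(f)=\rho\tau^2\|f\|_2^2$, and suppose that $\tau$ is smaller than a suitable absolute constant. Since $\int_{S^r}\gamma_2^2=2\beta(r-a)\tau^2$, the set $U_0=\{s\in S^r:\gamma_2(s)\le3\tau\}$ contains all of $S^r$ except for measure at most $\frac29\beta(r-a)$. So for each $s\in S^a$ there is some $u\in S^{r-a}$ with $u,su\in U_0$. It follows that $\gamma_2=O(\tau)$ on $U=U_0\cup U_0^{-1}\cup S^a$. The graph $H$ with edges $\{go,gso\}$, for $g\in\Gamma$ and $s\in U$, is of the kind described in the hypothesis. Hence $U^n$ has measure at least $\alpha n^d\beta$ for every $n\ge1$.

For $n=\lfloor c/\tau\rfloor$ and $s\in U^n$, \eqref{eq:subadd} gives $\gamma_2(s)\le1/2$, and so $\langle F,F_s\rangle\ge\|f\|_2^2/2$. By \eqref{eq:average} we obtain $\|f\|_1^2\ge\frac12\alpha n^d\beta\|f\|_2^2$. Whether or not $\tau$ is small, we therefore have the Nash inequality
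\[
\cE(f)\ge c\rho\|f\|_2^2\min\bigl\{1,(\beta\|f\|_2^2/\|f\|_1^2)^{2/d}\bigr\}.
\]

Apply this to $f_t=e^{-t(1-J)}J(o,\cdot)$. The function $u(t)=\|f_t\|_2^2$ satisfies $u(0)=1/\beta$ and $u'\le-c\rho u(\beta u)^{2/d}$, so $u(t)\le\beta^{-1}(1+c\rho t)^{-d/2}$. On the other hand $u(t)=\E q_{j+2}$, where $j$ is Poisson with mean $2t$. Since $q_{2k}$ is non-increasing, this gives $q_{2k}\le Cu((k-1)/2)$, and \eqref{eq:heat} follows.

For \eqref{eq:iso}, put $w=W(B,V\setminus B)$ and $f=W\mathbf 1_B$. Then $\|f-\mathbf 1_B\|_2^2\le\|f-\mathbf 1_B\|_1=2w$. The polynomial $\varphi(x)=T^{-1}\sum_{k=1}^Tx^k$ satisfies $\varphi(x)^2(1-x)\le\frac2T(1-\varphi(x))$ on $[-1,1]$. Indeed, on $[0,1]$ we have $1-\varphi(x)\ge(1-x^T)/2$, and on $[-1,0]$ we have $-1/T\le\varphi\le0$. The spectral theorem therefore gives $\cE(f)\le2w/T$.

Define $\eps$ by $w=\eps\min\{1,\rho T\}|B|$. We may assume that $\eps$ is small, as otherwise \eqref{eq:iso} holds. Put $n_1=\lceil\sqrt{\rho T}\rceil$. Then $n_1^2\tau^2=O(\eps)$, so $\gamma_2=O(\sqrt\eps)$ on $U^{n_1}$. Since $\|f-\mathbf 1_B\|_2^2\le2\eps|B|$, the same bound holds for the function $\gamma_2$ associated with $\mathbf 1_B$.

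For an indicator function $\gamma_1=\gamma_2^2$, so for $\mathbf 1_B$ we have $\gamma_1=O(\eps)$ on $U^{n_1}$. By \eqref{eq:subadd}, $\gamma_1\le1/2$ on $U^{n_1n_2}$, where $n_2=\lfloor c/\eps\rfloor$. Now \eqref{eq:average}, applied to $\mathbf 1_B$, gives $|B|\ge\frac12\alpha(n_1n_2)^d\beta$. Thus $\eps\ge c(\beta n_1^d/|B|)^{1/d}$, and \eqref{eq:iso} follows because $d\ge2$.
\end{proof}

To check the hypothesis of Proposition \ref{prop:geom} we use two results of Tessera and Tointon.
\begin{enumerate}
\item[(G1)] For each $K$ there exists $n_0$ such that, if a transitive graph $H$ satisfies $\beta_H(3n)\le K\beta_H(n)$ for some $n\ge n_0$, then $H$ has polynomial growth \cite{TT1}.
\item[(G2)] There is an absolute constant $\alpha_0>0$ such that every transitive graph $H$ of superlinear growth satisfies $\beta_H(n)\ge\alpha_0n^2\deg(H)$ for all $n\ge1$. This is \cite[Corollary 7.1]{TT2}, in the form used in \cite[\S4]{HST}.
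\end{enumerate}

\begin{lemma}\label{lem:fixed}
Let $G$ have growth degree $2\le d\le\infty$, and put $d_*=\min\{d,5\}$. With constants depending only on $G$,
\[
q_k^*\le C\beta^{-1}k^{-d_*/2},\qquad b(T)\asymp\Theta(T)\asymp\beta^{-1}\sum_{k=1}^Tk^{1-d_*/2}.
\]
Moreover, there exists $\delta_G\in(0,1/2]$ such that \eqref{eq:I} holds with $\delta=\delta_G$ whenever $T^{3-d_*/2}\le\beta$.
\end{lemma}

\begin{proof}
If $d<\infty$, take $a=\lceil r/2\rceil$. Then $\rho\ge c$ and $\beta_H(n)\ge\beta(na)\ge cn^{d_*}\beta$. If $d=\infty$, take $a=1$, so that $\rho\ge1/\beta(1)$. In this case $H$ does not have polynomial growth, and (G1) with $K=3^5$ gives $\beta_H(n)\ge cn^5\beta_H(1)$. Proposition \ref{prop:geom} now gives the upper bounds and \eqref{eq:I}.

For $d\ge5$, the lower bound on $\Theta\le b$ follows from $q_1=1/\beta$. For $d\le4$, take $f=(R-d_G(o,\cdot))_+$ with $R=Cr\sqrt k$. If $C$ is large, then $\cE(f)\le r^2\beta(R+r)\le\|f\|_2^2/(2k)$. By Jensen's inequality,
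\[
\|f\|_2^2/4\le\langle f,J^{2k}f\rangle\le q_{2k}\|f\|_1^2\le q_{2k}\,\beta(R)\|f\|_2^2.
\]
Hence $q_{2k}\ge c\beta^{-1}k^{-d/2}$, which gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $d\in\{2,3\}$. Put $T=\lfloor c\beta^{2/(6-d)}\rfloor$, where $c>0$ is a small constant. By Lemma \ref{lem:fixed}, $Tb(T)\asymp T^{3-d/2}/\beta$, which can be made as small as we like. So Corollary \ref{cor:crude} gives $\lambda_c\le1+2/T$.

The lemma also gives $\sum_{n\le T}\Theta(n)\ge2c'Tb(T)$, with $c'>0$ independent of $c$. If $c$ is small enough and $\lambda=1+c'b(T)$, then Proposition \ref{prop:mean} gives $\fm_T(\lambda)\le\lambda^T(1-c'Tb(T))<1$. So $\lambda_c\ge1+c'b(T)$. Both $1/T$ and $b(T)$ have order $r^{1-d}$, and $\beta p_c(G_r)=\lambda_c+O(r^{-d})$ by \eqref{eq:pclambda}. This proves (i).

Now suppose that $d\ge4$, and write $\Theta=\Theta(\beta)$. By Lemma \ref{lem:fixed}, $\Theta$ has order $\beta^{-1}\log\beta$ if $d=4$ and order $\beta^{-1}$ otherwise. In both cases
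\begin{equation}\label{eq:local}
\sum_{\beta/\log^4\beta\,<\,k\,\le\,\beta}kq_k^*=o(\Theta).
\end{equation}
Put $\ell=\lfloor\beta/\log^2\beta\rfloor$ and $T=\lfloor c/\Theta\rfloor$. Here $c\le1/2$ is a constant small enough that \eqref{eq:A} holds. For large $r$ we have $\ell\le T\le\beta$, so $(J,T)$ is $\delta_G$-admissible.

We have $\ell\Theta\to0$, and \eqref{eq:local} gives $Tb_\ell(T)\to0$. Together with Proposition \ref{prop:mean}, it also shows that for fixed $\eps\in(0,1)$,
\[
\fm_\ell\bigl(1+(1\pm\eps)\Theta\bigr)=1+(\pm\eps+o(1))\,\ell\Theta.
\]
With the minus sign, Proposition \ref{prop:brw}(i) gives $\lambda_c\ge1+(1-\eps)\Theta$ for large $r$. With the plus sign, apply Proposition \ref{prop:brw}(ii) and Theorem \ref{thm:criterion} with $\delta=\min\{\delta_G,c\eps/4\}$. This gives $\lambda_c\le1+(1+2\eps)\Theta$ for large $r$. Hence $\lambda_c-1\sim\Theta$.

Finally, \eqref{eq:pclambda} gives $\beta p_c(G_r)=\lambda_c-(1+o(1))/(2\beta)$, and the terms $k=1,2$ contribute $5/(2\beta)$ to $\Theta$. This proves (ii).
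\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
We first show that
\begin{equation}\label{eq:ruzsa}
\beta(r)^2\le\beta(r-1)^3\qquad(r\ge4),
\end{equation}
by the argument of Ruzsa's triangle inequality. For each $w$ within distance $r$ of $o$, choose $x$ with $d_G(o,x)\le r-2$ and $d_G(x,w)\le2$. Every $y$ within distance $1$ of $x$ satisfies $d_G(o,y)\le r-1$ and $d_G(y,w)\le3$. Counting the pairs $(y,w)$ gives $\beta(r)\beta(1)\le\beta(r-1)\beta(3)$. Multiplying by the inequality $\beta(r)\le\beta(r-1)\beta(1)$ yields \eqref{eq:ruzsa}.

By (G2), Proposition \ref{prop:geom} applies with $a=1$, $d=2$ and an absolute constant $\alpha$. Thus $\rho\beta=\beta(r-1)$. Put $T=\lfloor c_0\sqrt{\beta(r-1)}\rfloor$, where $c_0\le1$ is an absolute constant to be chosen. If $T=0$, then $\beta(r-1)$ is bounded, and the theorem follows from the bound $p_c(G_r)\le C/\deg(G_r)$ of \cite{HST}. So assume that $T\ge1$.

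We claim that \eqref{eq:I} holds with an absolute $\delta$ that does not depend on $c_0$. There are three cases.
\begin{itemize}
\item If $\rho T\ge1$, it follows from \eqref{eq:iso}, since $\beta\rho T\ge T^3$.
\item If $|B|\le\beta/2$, then $W(B,V\setminus B)\ge|B|/2$, since every entry of $W$ is at most $1/\beta$.
\item If $\rho T<1$ and $|B|>\beta/2$, then \eqref{eq:iso} gives $W(B,V\setminus B)\ge c\sqrt{\rho^2T^2\beta|B|}$. This suffices, since $\rho^2\beta\ge\sqrt{\beta(r-1)}\ge T$ by \eqref{eq:ruzsa}.
\end{itemize}

By \eqref{eq:heat} we have $Tb(T)\le CT^2/\beta(r-1)\le Cc_0^2$. For small enough $c_0$, Corollary \ref{cor:crude} and \eqref{eq:pclambda} therefore give $\beta p_c(G_r)\le\lambda_c\le1+2/T$, as required.
\end{proof}

\end{document}
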